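\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\vol}{\mathrm{vol}}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}

\title{Contact forms with Bernoulli Reeb flow in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every co-orientable contact structure on a closed connected three-manifold is defined by a smooth contact form whose Reeb flow is Bernoulli, and in particular ergodic, with respect to the contact volume. The form can be adapted to any supporting open book. Hence contact topology puts no obstruction to the ergodicity of three-dimensional Reeb flows.
\end{abstract}

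\maketitle

\section*{Introduction and main result}

A basic question of smooth ergodic theory is whether the topology of a manifold can prevent conservative systems on it from being ergodic. One usually asks for more, namely for non-zero Lyapunov exponents and for the Bernoulli property. A flow is called Bernoulli if its time-$t$ maps, $t\neq 0$, are measurably isomorphic to Bernoulli shifts. Katok \cite{kat79} constructed area-preserving Bernoulli diffeomorphisms with non-zero exponents on all closed surfaces. The analogous result for volume-preserving diffeomorphisms in higher dimension is due to Dolgopyat and Pesin \cite{dp02}, and the one for volume-preserving flows in dimension at least three to Hu, Pesin and Talitskaya \cite{hpt04}.

Here we study this question for Reeb flows. Let $M$ be a closed three-manifold. A smooth 1-form $\alpha$ on $M$ is a contact form if $\alpha\wedge d\alpha$ vanishes nowhere, and its kernel is then a co-oriented contact structure. The Reeb vector field spans the kernel of $d\alpha$ and is normalized so that $\alpha$ takes the value 1 on it. Its flow preserves the volume form $\alpha\wedge d\alpha$, to which all our measure-theoretic statements refer. Different forms with the same kernel can have very different Reeb flows, and one may ask whether an ergodic one is always among them.

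This is known for special contact structures. Geodesic flows of negatively curved surfaces are Bernoulli, and so are the contact Anosov flows which Foulon and Hasselblatt \cite{fh13} obtained by surgery. Donnay \cite{don88} and Burns and Gerber \cite{bg89} found ergodic geodesic flows also on the two-sphere. Ergodic perturbations of periodic flows go back to Katok \cite{kat73}, and Casals and Sp\'a\v{c}il \cite{cs16} discuss ergodic Reeb flows on the standard spheres. A list of three-dimensional examples can be found in \cite[Section 3.3]{cht18}.

For an arbitrary contact structure, the closest result we know of is by Colin, Dehornoy, Hryniewicz and Rechtman \cite{cdhr24}: transitivity is $C^1$-generic among Reeb vector fields. This gives neither ergodicity nor smooth examples. Nor can smooth genericity be expected, because the invariant tori of KAM theory survive small perturbations. To our knowledge, even the existence of a smooth Reeb flow with a dense orbit has not been established for all contact three-manifolds. Our result is the following.

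\begin{theorem*}
Let $M$ be a closed connected three-manifold and let $\xi$ be a co-oriented contact structure on it. Then $\xi$ is the kernel of a smooth contact form $\alpha$ whose Reeb flow is Bernoulli and has non-zero Lyapunov exponents along $\xi$ almost everywhere.

Moreover, one can require that $\alpha$ be adapted, up to isotopy, to a given open book supporting $\xi$, that the total volume be $1$, and that the metric entropy be smaller than a given positive number.
\end{theorem*}

We mention two consequences. A contact vector field which preserves $\alpha$ corresponds to a function which is constant along the Reeb orbits. So for our forms the identity component of the group of strict contactomorphisms is just the Reeb flow, compare \cite{cs16}. Secondly, $\alpha$ is the canonical contact form of the sub-Riemannian metric $d\alpha(\cdot,J\cdot)$, for any compatible complex structure $J$ on $\xi$. Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{cht18} proved that the sub-Laplacian of such a metric is quantum ergodic when the Reeb flow is ergodic. Hence every closed connected contact three-manifold carries a quantum ergodic sub-Laplacian.

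It is tempting to prove the theorem by taking an open book, representing its monodromy by one of the smooth pseudo-Anosov models of Gerber and Katok \cite{gk82}, and suspending. There are two obstacles. First, the return map of a Reeb flow must be exact. Second, its action function is the return time and must be positive. One cannot achieve this by adding a large constant, because at the boundary of the page the return time is prescribed: it is the period of the binding multiplied by the rotation number of the return map.

The second obstacle is overcome by the idea with which Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{abhs19} produced contact forms of large systolic ratio. They give almost all the area of the page to a collar of its boundary, so that the monodromy has a negligible effect on the return time. In their construction the collar is invariant and is filled with plugs, which rules out ergodicity. We take as our large collar the region in which a pseudo-Anosov map is slowed down near a singular point. The slow-down and the cone estimate behind it are Katok's \cite{kat79}. Our observation is that this region can be given arbitrarily large area while almost every orbit still leaves it and the action stays bounded. The first obstacle is overcome by adding marked points, pushing them around the page, and blowing them up to discs whose areas cancel the flux. Reeb flows with pseudo-Anosov return maps, modified near some orbits, were used for Floer-theoretic purposes by Colin and Honda \cite{ch13} and by Zung \cite{zun24}.

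The pseudo-Anosov map is chosen in Section \ref{monodromy}. In Section \ref{return} we slow it down and prove ergodicity, by means of a criterion of Katok and Burns \cite{kb94}. The contact form is built in Section \ref{theproof}. The argument relies on the theory of surface homeomorphisms and says nothing about higher dimensions.

\section{A special monodromy}
\label{monodromy}

Let $\Sigma$ be a compact connected oriented surface with boundary circles $C_1,\dots,C_\ell$, where $\ell\geq 1$. Given a finite set $P$ in the interior of $\Sigma$, let $\Mod(\Sigma,P)$ be the group of isotopy classes of orientation preserving homeomorphisms which fix $\partial\Sigma\cup P$ pointwise, and set $\Mod(\Sigma):=\Mod(\Sigma,\emptyset)$. By collapsing each $C_j$ to a point $z_j$ we obtain a closed surface $X$. We put $Z:=\{z_1,\dots,z_\ell\}$.

A class $g\in \Mod(\Sigma,P)$ is pseudo-Anosov if the class which it induces on $(X,P\cup Z)$ contains a homeomorphism $F$ of the following kind, see \cite{fm12}. There are a number $\Lambda>1$, a finite invariant set $S\supset P\cup Z$, and an atlas of positive charts $(u,s)$ on $X^\circ:=X\setminus S$ with transition maps $\pm\,\mathrm{id}+\mathrm{const}$, in which
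\[
F(u,s)=\pm(\Lambda u,\Lambda^{-1}s)+\mathrm{const}.
\]
The flat metric $du^2+ds^2$ has a conical point of angle $p_x\pi$, with $p_x\geq 1$ an integer, at each $x\in S$. The area form $\omega_0:=du\wedge ds$ is $F$-invariant. If $\mu$ is a closed 1-form on $X^\circ$, or a primitive of $\omega_0$, its residue $\res_x\mu$ is the limit of its integrals over counterclockwise loops shrinking to $x$.

\begin{proposition}
\label{prop1}
For every $h\in \Mod(\Sigma)$ there are a finite set $P$ and a pseudo-Anosov class $g\in \Mod(\Sigma,P)$ such that:
\begin{enumerate}[(i)]
\item forgetting the points of $P$ turns $g$ into $h$;
\item the fractional Dehn twist coefficient $c_j(g)$ at $C_j$ is positive for every $j$;
\item $\omega_0$ has a primitive $\lambda_0$ on $X^\circ$ such that $F^*\lambda_0-\lambda_0$ is exact and $\res_x\lambda_0>0$ for every $x\in S\setminus Z$.
\end{enumerate}
\end{proposition}

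Before the proof, we describe $F$ near $S$ and recall what we need about the numbers $c_j$. Near $x\in S$ we center the charts at $x$, so that $(u,s)$ is defined up to sign. We use polar coordinates $(r,\theta)$, in which $r$ is the distance from $x$ and $\theta\in \R/\Z$ is proportional to the angle, increases clockwise, and vanishes on one of the rays $\{u=0\}$. At $z_j$, the coordinate $\theta$ induces the boundary orientation of $C_j$. We have
\[
\omega_0=d\theta\wedge dy, \qquad \mbox{where } y:=\tfrac12\, p_x\pi r^2.
\]
Set $m:=\log\Lambda$ and $V:=m(u\partial_u-s\partial_s)$, and write $\phi_W^t$ for the flow of a vector field $W$. Near $x$ we have $F=R_x\circ\phi_V^1$, where $R_x$ maps a disc around $x$ to a disc around $F(x)$ by $(r,\theta)\mapsto (r,\theta+k_x/p_x)$, for some integer $k_x$. In time one, the flow of $V$ changes $r$ at most by a factor $\Lambda$.

Fix $r_0>0$ so small that the closed discs of radius $2\Lambda^4r_0$ around the points of $S$ are embedded and disjoint. An inequality like $r\leq r_0$ will always refer to these discs. Let $\chi(r)$ be a smooth function which equals 1 for $r\leq \Lambda^3r_0$ and is supported in $\{r<2\Lambda^3r_0\}$. Define a function $G$, a vector field $Y$ and a diffeomorphism $F_0$ of $X^\circ$ by
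\[
G:=m\,\chi(r)\,us, \qquad \imath_Y\omega_0=dG, \qquad F_0:=F\circ\phi_Y^{-1}.
\]
Then $F_0$ preserves $\omega_0$, and
\begin{equation}
\label{rotation}
Y=V \ \mbox{ on } \{r\leq\Lambda^3r_0\}, \qquad F_0=R_x \ \mbox{ on } \{r\leq\Lambda^2r_0\}.
\end{equation}

Let $T_\gamma$ denote the right-handed Dehn twist along a curve $\gamma$, and let $\tau_j$ be the one along $C_j$. It is central and has the form $(r,\theta)\mapsto(r,\theta+\nu(r))$ near $z_j$, where $\nu$ is a smooth function which equals 0 near $r=0$ and 1 near $r=r_0$. The fractional Dehn twist coefficients $c_j:\Mod(\Sigma,P)\to\R$ have the following properties, see \cite{hkm07,ik17}.
\begin{enumerate}[({A}1)]
\item $c_j(g^n)=n\,c_j(g)$ for $n\in \Z$, and $|c_j(gg')-c_j(g)-c_j(g')|\leq 1$.
\item $c_j(\tau_ig)=c_j(g)+\delta_{ij}$. If $\gamma$ is not parallel in $\Sigma\setminus P$ to a boundary circle, then $c_j(T_\gamma)=0$ and $c_j(T_\gamma g)\geq c_j(g)$.
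\item If $g$ is pseudo-Anosov, then $R_{z_j}$ is the rotation by $c_j(g)$ modulo 1. The class $g$ is represented by the map which equals
\[
(r,\theta)\mapsto \bigl(r,\theta+c_j(g)\,\nu(r)\bigr)
\]
on the disc $\{r\leq r_0\}$ around each $z_j$, and equals $F_0$ elsewhere.
\end{enumerate}
Statement (A3) is the usual description of $c_j(g)$ as the total rotation of the prongs at $z_j$, because the flow of $Y$ preserves each prong.

\begin{proof}[Proof of Proposition \ref{prop1}]
Let $d$ be the dimension of $H_1(X;\R)$. Represent $h$ by a diffeomorphism, still called $h$, which is the identity on a collar $N$ of $C_1$. Let $P$ consist of $2d+4$ points in the interior of $N$. We regard $H^1(X;\R)$ as the subspace of $H^1(\Sigma\setminus P;\R)$ on which all the residues at $P\cup Z$ vanish.

We first lift $h$ to a class $k\in\Mod(\Sigma,P)$ with the following property:
\begin{enumerate}
\item[($*$)] every $v\in H^1(X;\R)$ equals $k^*\eta-\eta$ for some $\eta\in H^1(\Sigma\setminus P;\R)$ whose residues at $P$ are non-negative.
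\end{enumerate}
For $x\in P$, let $\eta_x$ be dual to an arc in $N$ from $x$ to $C_1$. It has residue 1 at $x$ and residue 0 at the other points of $P$, and $h^*\eta_x=\eta_x$. Let $\gamma$ be a simple closed curve which meets $P$ only at $x$, and let $\gamma^\pm$ be the boundary circles of a thin annulus around it. The point-pushing map $\pi:=T_{\gamma^+}T_{\gamma^-}^{-1}$ is trivial in $\Mod(\Sigma)$. The homology classes of $\gamma^+$ and $\gamma^-$ differ by a loop around $x$, so
\[
\pi^*\eta=\eta\pm(\res_x\eta)\,\gamma^* \qquad \forall \eta\in H^1(\Sigma\setminus P;\R),
\]
where $\gamma^*\in H^1(X;\R)$ is the intersection number with $\gamma$. Both signs can be obtained, by using $\pi$ or $\pi^{-1}$. Take simple closed curves $\gamma_1,\dots,\gamma_d$ which form a basis of $H_1(X;\R)$, and distinct points $x_i^\pm\in P$, $1\leq i\leq d$. Let $k$ be $h$ precomposed with one push of each $x_i^\pm$ along a curve isotopic to $\gamma_i$, with signs chosen so that
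\[
k^*\eta_{x_i^\pm}-\eta_{x_i^\pm}=\pm\gamma_i^*.
\]
The different pushes do not interfere, because the classes $\gamma_i^*$ have no residues. Every $v$ is a non-negative combination of the classes $\pm\gamma_i^*$, so ($*$) holds.

Twists along separating curves act trivially on $H^1(\Sigma\setminus P;\R)$. Therefore, (i) and ($*$) persist when $k$ is multiplied by a product of such twists which is trivial in $\Mod(\Sigma)$. All the modifications below are of this kind.

Let $\delta_j$ be a curve which, together with $C_j$, bounds an annulus containing exactly one point of $P$. Then $\tau_jT_{\delta_j}^{-1}$ is trivial in $\Mod(\Sigma)$. By (A1) and (A2), the class
\[
k_1:=\Bigl(\prod_{i=1}^\ell \tau_i^{n}\,T_{\delta_i}^{-n}\Bigr)\,k
\]
satisfies $c_j(k_1)\geq n+c_j(k)-\ell$. We fix $n$ so large that $c_j(k_1)>1$ for every $j$.

Next we use the curve graph of $X\setminus(P\cup Z)$. By Masur and Minsky \cite{mm99}, it is Gromov hyperbolic, and the classes acting on it loxodromically are exactly the pseudo-Anosov ones. Let $\gamma$ bound a disc in $\Sigma$ which contains two points of $P$. Let $\gamma'$ be its image under a high power of some pseudo-Anosov element of $\Mod(\Sigma,P)$. Then $\gamma'$ bounds a disc as well, and the two curves fill. By Thurston's construction \cite[Theorem 14.1]{fm12},
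\[
g_0:=T_\gamma T_{\gamma'}^{-1}
\]
is pseudo-Anosov. By (A2), both $c_j(g_0)$ and $c_j(g_0^{-1})$ are non-negative, and hence $c_j(g_0)=0$.

Let $g_0^+$ and $g_0^-$ be the attracting and the repelling point of $g_0$ in the Gromov boundary. The stabilizer of $g_0^-$ in the mapping class group of $(X,P\cup Z)$ is virtually cyclic \cite{bf02} and contains $g_0$, so it does not contain $T_\gamma$. Hence one of the two classes $k_1$ and $T_\gamma k_1$, call it $k_2$, does not send $g_0^+$ to $g_0^-$. By (A2), $c_j(k_2)>1$. Set
\[
g:=g_0^q\,k_2
\]
and fix a vertex $o$. For $q\to\infty$, the points $go$ and $g^{-1}o$ converge to the distinct boundary points $g_0^+$ and $k_2^{-1}g_0^-$. So their Gromov product at $o$ stays bounded, while the distance from $o$ to $go$ diverges. Therefore $g$ is loxodromic, and hence pseudo-Anosov, when $q$ is large. By (A1) we have $c_j(g)\geq c_j(k_2)-1>0$. This proves (i) and (ii).

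Finally, since $Z$ is not empty, $\omega_0$ has a primitive $\mu$ on $X^\circ$ with residue 1 at every point of $S\setminus Z$. The map $F$ permutes these points and fixes those of $Z$. So the closed form $F^*\mu-\mu$ has no residues and defines a class $v\in H^1(X;\R)$. By ($*$), there is a closed form $\eta$ on $X\setminus(P\cup Z)$ with non-negative residues at $P$ such that $F^*[\eta]-[\eta]=-v$. Then $\lambda_0:=\mu+\eta$ satisfies (iii).
\end{proof}

\section{Construction of the return map}
\label{return}

We keep the objects given by Proposition \ref{prop1} and set $\rho_x:=\res_x\lambda_0$. By exactness, $\rho_{F(x)}=\rho_x$. After adding an exact form to $\lambda_0$, we may assume that
\[
\lambda_0=-(y+\rho_x)\,d\theta \qquad \mbox{on } \{r\leq\Lambda r_0\}.
\]
The maps $F$ and $F_0$ differ by a Hamiltonian diffeomorphism, so there is a function $\sigma$ on $X^\circ$ with
\[
F_0^*\lambda_0-\lambda_0=d\sigma.
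\]
By (\ref{rotation}), $\sigma$ equals a constant $\sigma_x$ on the disc $\{r\leq\Lambda r_0\}$ around $x$.

In this section we change the area form near $S$, leaving $F_0$, $G$ and $\sigma$ as they are. The area $a_j$ which is added at $z_j$ is a free parameter. Norms of tangent vectors and of differentials refer to the flat metric on $X^\circ$.

\begin{proposition}
\label{prop2}
There is a constant $C$ with the following property. For all positive numbers $a_1,\dots,a_\ell$ there are a smooth structure on $X$ extending that of $X^\circ$, a smooth area form $\omega$ on $X$, and a smooth primitive $\lambda$ of $\omega$ on $X\setminus Z$, such that:
\begin{enumerate}[({a}1)]
\item $G$ is smooth on $X$, the map $F_0$ is a diffeomorphism of $X$ preserving $\omega$, and $F_0^*\lambda-\lambda=d\sigma$;
\item on the disc $\{r\leq r_0\}$ around $z_j$ there is an increasing function $I=I(r)$, with $I(0)=0$, such that
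\[
\omega=d\theta\wedge dI, \qquad \lambda=(a_j-\rho_{z_j}-I)\,d\theta,
\]
and $G$ is a smooth function of $(I,\theta)$ which vanishes to infinite order at $I=0$;
\item away from these $\ell$ discs, $\omega$ and $\lambda$ do not depend on $a_1,\dots,a_\ell$, and the vector field $X_G$ defined by $\imath_{X_G}\omega=dG$ satisfies $|\lambda(X_G)|\leq C$ on all of $X\setminus Z$;
\item the diffeomorphism $f:=F_0\circ\phi^1_{X_G}$ is ergodic with respect to $\omega$;
\item $\liminf_{n\to\infty}\frac1n\log\|df^n\|>0$ almost everywhere, $\|df\|\geq 1$, and
\[
\int_X\log\|df\|\;\omega\leq C\log\bigl(2+\max_j a_j\bigr).
\]
\end{enumerate}
\end{proposition}

Ergodicity will come from the following criterion of Katok and Burns \cite[Theorem 4.1]{kb94}, which we state only for surfaces.

\begin{proposition}
\label{prop3}
Let $f$ be a smooth area-preserving diffeomorphism of a closed Riemannian surface $X$ and let $U\subset X$ be open. Let $\widehat Q:TU\to\R$ be continuous and positively homogeneous of degree one on the fibers. Assume that:
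\begin{enumerate}[({b}1)]
\item $TU$ is the sum of two continuous line fields, and $\widehat Q$ is positive on the non-zero vectors of the first one and negative on those of the second one;
\item $\widehat Q(df^nv)\geq \widehat Q(v)$ whenever $n\geq 1$ and both $v$ and $df^nv$ are in $TU$;
\item there is $\epsilon>0$ such that for almost every $z\in U$ one can find $k,l\geq 1$ with $f^k(z),f^{-l}(z)\in U$ and
\[
\widehat Q(df^kv)\geq \widehat Q(v)+\epsilon|v|, \qquad \widehat Q(df^{-l}v)\leq \widehat Q(v)-\epsilon|v| \qquad \forall v\in T_zX.
\]
\end{enumerate}
Then each connected component of $\bigcup_{n\in\Z}f^n(U)$ lies, up to a null set, in a single ergodic component of $f$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop2}]
Put $a_x:=\rho_x$ for $x\in S\setminus Z$, and $a_{z_j}:=a_j$. These numbers are positive by Proposition \ref{prop1} (iii). Let $e_x$ be the value of $y$ at $r=r_0$. Choose a smooth convex function
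\[
K=K_x:[-a_x,+\infty)\to[0,+\infty)
\]
which vanishes to infinite order at $-a_x$, has positive derivative elsewhere, and satisfies $K(J)=J$ for $J\geq e_x$. This amounts to choosing a non-decreasing function $K'$ on $[-a_x,e_x]$ which goes from 0 to 1 and has integral $e_x$, and is possible because $0<e_x<e_x+a_x$. We use the same $K$ for all the points of an $F$-orbit in $S$, and the functions at $S\setminus Z$ are chosen once and for all.

Near $x$, define functions $J$, $I$ and $\psi$ of $r$ by
\[
K(J)=y, \qquad I:=J+a_x, \qquad \psi:=K'(J).
\]
Then $\psi$ is positive for $r>0$, is non-decreasing, and equals 1 for $r\geq r_0$. We extend it by 1 to a smooth function on $X^\circ$. We declare $\sqrt{I/\pi}\,e^{-2\pi i\theta}\in\C$ to be a smooth chart at $x$, and set
\[
\omega:=\frac{\omega_0}{\psi}, \qquad
\lambda:=\begin{cases} -(J+\rho_x)\,d\theta & \mbox{on } \{r\leq r_0\},\\ \lambda_0 & \mbox{elsewhere.}\end{cases}
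\]
Near $x$ we have $\omega=d\theta\wedge dI$, which is the standard area form of the chart, and $\lambda=(a_x-\rho_x-I)\,d\theta$. If $x\notin Z$, then $\lambda=-I\,d\theta$ is smooth at $x$. On $\{r\leq r_0\}$ the function $G=m\,us$ has the form
\[
G=y\,w(\theta)=K(J)\,w(\theta),
\]
where $w$ is smooth and does not depend on $K$. So $G$ vanishes to infinite order at $I=0$ and is smooth on $X$. By (\ref{rotation}), $F_0$ is a rotation in the new charts. This proves (a1), (a2) and the first claim of (a3).

We have $X_G=\psi Y$. On the disc $\{r\leq r_0\}$ around $x=z_j$, this vector field has $\theta$-component $K'(J)\,w(\theta)$. By convexity, $(e_x-J)K'(J)\leq K(e_x)-K(J)\leq e_x$. Since also $K'\leq 1$, we get
\[
|\lambda(X_G)|\leq\|w\|_\infty\,|J+\rho_x|\,K'(J)\leq\|w\|_\infty\bigl(|e_x+\rho_x|+e_x\bigr).
\]
This bound does not involve $a_j$, and (a3) follows.

We now describe $f$. A trajectory of $Y$ which starts outside $\{r<\Lambda r_0\}$ does not enter $\{r<r_0\}$ within time one. Since $\psi\leq 1$, a trajectory of $\psi Y$ which starts in $\{r\leq\Lambda r_0\}$ stays in $\{r\leq\Lambda^2r_0\}$ for time one. By (\ref{rotation}), we conclude that
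\begin{equation}
\label{formf}
f=R_x\circ\phi^1_{\psi V} \ \mbox{ on } \{r\leq\Lambda r_0\}, \qquad f=F \ \mbox{ elsewhere}.
\end{equation}

Consider the quadratic form $Q:=du^2-ds^2$, which is well defined on $TX^\circ$. We claim that
\begin{equation}
\label{monotone}
Q(df\,v)>Q(v) \qquad \mbox{for every non-zero } v\in TX^\circ.
\end{equation}
Where $f=F$, the difference of the two sides at $v=(v_1,v_2)$ is $(\Lambda^2-1)v_1^2+(1-\Lambda^{-2})v_2^2$. The maps $R_x$ preserve $Q$. The linearized flow of $\psi V$ is given by
\[
\dot v_1=m\bigl(\psi v_1+u\,\psi'(r)\,dr(v)\bigr), \qquad \dot v_2=-m\bigl(\psi v_2+s\,\psi'(r)\,dr(v)\bigr).
\]
Using $uv_1+sv_2=r\,dr(v)$, we find
\[
\frac{d}{dt}Q(v)=2m\bigl(\psi\,|v|^2+r\,\psi'(r)\,dr(v)^2\bigr)>0,
\]
and (\ref{monotone}) is proved.

Let $U$ be the complement in $X$ of the discs $\{r\leq r_0\}$. It is connected, and its closure is a compact subset of $X^\circ$. We apply Proposition \ref{prop3} to the function $\widehat Q:=\mathrm{sign}(Q)\,|Q|^{1/2}$. Condition (b1) holds for the line fields spanned by $\partial_u$ and $\partial_s$, and (b2) follows from (\ref{monotone}). By (\ref{monotone}) and compactness, there is $\epsilon>0$ such that
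\[
\widehat Q(df\,v)\geq\widehat Q(v)+\epsilon|v|, \qquad \widehat Q(df^{-1}v)\leq\widehat Q(v)-\epsilon|v| \qquad \forall v\in TU.
\]
By (\ref{monotone}), these inequalities persist for all higher positive and negative iterates. Together with Poincar\'e recurrence, this gives (b3). Hence $U$ lies in a single ergodic component.

To obtain (a4), it remains to show that almost every orbit meets $U$. Suppose that the forward orbit of a point with coordinate $u_0\neq0$ stays in $\{r\leq r_0\}$. The maps $R_x$ preserve $r$ and $|u|$. Along the flow of $\psi V$, the function $|u|$ increases, and hence $r\geq|u_0|$ and
\[
\frac{d}{dt}|u|=m\,\psi(r)\,|u|\geq m\,\psi(|u_0|)\,|u|.
\]
By (\ref{formf}), $|u|$ grows exponentially along the orbit, which is absurd. The rays $\{u=0\}$ have measure zero, so (a4) holds.

By compactness, there is also $\epsilon'>0$ such that $Q(df\,v)-Q(v)\geq\epsilon'|v|^2\geq\epsilon' Q(v)$ for $v\in TU$. Let $v=\partial_u$, and let $N_n$ be the number of visits to $U$ of the orbit of its base point at the times $0,\dots,n-1$. Then
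\[
|df^nv|^2\geq Q(df^nv)\geq(1+\epsilon')^{N_n}.
\]
By ergodicity, $N_n/n$ has a positive limit almost everywhere. This proves the first two claims of (a5).

Where $f=F$, we have $\log\|df\|=m$ and $\omega=\omega_0$. The differential of $\psi V$ has norm at most $m(\psi+r\psi')$, and its flow preserves $\omega$. So Gronwall's inequality and (\ref{formf}) give
\[
\int_{\{r\leq\Lambda r_0\}}\log\|df\|\;\omega\leq m\int_{\{r\leq\Lambda^2r_0\}}\Bigl(1+\frac{r\psi'}{\psi}\Bigr)\,\omega_0.
\]
On the disc around $x$ we have $r\,dy=2y\,dr$ and $\int_0^{e_x}dy/\psi=e_x+a_x$. By Fubini's theorem and Jensen's inequality,
\[
\int\frac{r\psi'}{\psi}\,\omega_0=2\int_0^{r_0}y\,(\log\psi)'\,dr=2\int_0^{e_x}\log\frac1\psi\;dy\leq 2e_x\log\frac{e_x+a_x}{e_x}.
\]
The last claim of (a5) follows.
\end{proof}

\section{Proof of the main theorem}
\label{theproof}

A contact form on the oriented manifold $M$ is adapted to an open book if it induces the given orientation, its differential is a positive area form on the pages, and it is positive on the binding. By Giroux \cite{gir02}, see also \cite{etn06}, every contact structure is supported by an open book, meaning that it is the kernel of an adapted form. Moreover, the kernels of two forms adapted to the same open book are isotopic. An open book is determined, up to orientation preserving diffeomorphism, by its page $\Sigma$ and its monodromy $h\in\Mod(\Sigma)$.

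Let $(\Sigma,h)$ be the page and the monodromy of any open book supporting $\xi$. By the facts above and Gray's stability theorem, it suffices to find a contact form with the required dynamics which is adapted to some open book with page $\Sigma$ and monodromy $h$.

We apply Proposition \ref{prop1} to $h$ and write $c_j:=c_j(g)>0$ and $\sigma_j:=\sigma_{z_j}$. Given a large number $\kappa$, we set
\begin{equation}
\label{choice}
L_j:=\frac{\kappa+\sigma_j}{c_j}, \qquad a_j:=L_j+\rho_{z_j}.
\end{equation}
These numbers are positive when $\kappa$ is large, and we apply Proposition \ref{prop2} to $a_1,\dots,a_\ell$. We identify $\Sigma$ with the surface obtained from $X$ by replacing each $z_j$ with the circle $\{I=0\}$, and use $(I,\theta)$ as smooth coordinates near it. Then $F_0$, $G$, $\sigma$, $\omega$ and $\lambda$ are smooth on $\Sigma$. Near $C_j$ we have
\[
\lambda=(L_j-I)\,d\theta, \qquad F_0(I,\theta)=(I,\theta+c_j).
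\]

Consider the mapping torus
\[
\Sigma(F_0):=\bigl([0,1]\times\Sigma\bigr)/\sim, \qquad (1,z)\sim(0,F_0(z)),
\]
and denote the first coordinate by $t$. Near the $j$-th boundary torus, $\vartheta:=\theta+c_jt$ is a well-defined function with values in $\R/\Z$, and $(\vartheta,I,t)\in\R/\Z\times[0,I_0)\times\R/\Z$ are coordinates, for some $I_0>0$. We collapse the circles $\{I=0,\ \vartheta=\mathrm{const}\}$ to points and take
\[
(\vartheta,\zeta), \qquad \zeta:=\sqrt{I/\pi}\,e^{2\pi it},
\]
as smooth coordinates. The result is a closed manifold $M'$, oriented by $dt\wedge\omega$, with an open book whose pages are the level sets of $t$ and whose binding is $\{\zeta=0\}$.

Its monodromy is the return map of the vector field which equals $\partial_t-c_j(1-\nu(r))\,\partial_\theta$ near $C_j$ and $\partial_t$ elsewhere. Indeed, near the binding this vector field generates the rotations of $\zeta$. Its return map is the map described in (A3), which represents $h$ by Proposition \ref{prop1} (i). So $M'$ carries the open book we want.

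Let $\beta:[0,1]\to[0,1]$ be a smooth non-decreasing function which equals 0 near 0 and 1 near 1. Let $\tilde\sigma$ be a smooth function which is supported in the discs $\{r<\Lambda r_0\}$ around $Z$, depends only on $r$ there, and equals $\sigma_j$ on the disc $\{r\leq r_0\}$ around $z_j$. It is $F_0$-invariant by (\ref{rotation}). Neither function depends on $\kappa$. On $[0,1]\times\Sigma$ we define
\[
\alpha:=\lambda+\kappa\,dt+d\bigl(\beta\,\sigma+(t-\beta)\,\tilde\sigma\bigr)+\beta'\,G\,dt.
\]
Near $t=0$ this form is $\lambda+\kappa\,dt+d(t\tilde\sigma)$. By (a1), near $t=1$ it is $F_0^*\lambda+\kappa\,dt+d((t-1)\tilde\sigma)$. Hence $\alpha$ descends to $\Sigma(F_0)$.

By (\ref{choice}), near the $j$-th boundary torus we have
\[
\alpha=(L_j-I)\,d\theta+c_jL_j\,dt+\beta'G\,dt=(L_j-I)\,d\vartheta+c_jI\,dt+\beta'G\,dt.
\]
The function $I$ and the form $I\,dt$ are smooth in $\zeta$, and by (a2) the form $\beta'G\,dt$ vanishes to infinite order at $\zeta=0$. So $\alpha$ is smooth on $M'$. Along the binding,
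\[
\alpha=L_j\,d\vartheta, \qquad \alpha\wedge d\alpha=c_jL_j\,d\vartheta\wedge dI\wedge dt,
\]
where $dI\wedge dt$ is the standard area form of the $\zeta$-plane. Since $c_j$ and $L_j$ are positive, $\alpha$ is a positive contact form along the binding and is positive on it.

Away from the binding, set $W:=\partial_t+\beta'X_G$. Then
\[
d\alpha=\omega+\beta'\,dG\wedge dt=\imath_W(dt\wedge\omega), \qquad \alpha\wedge d\alpha=\alpha(W)\,dt\wedge\omega,
\]
and
\[
\alpha(W)=\kappa+\tilde\sigma+\beta'\Bigl(\sigma-\tilde\sigma+G+\lambda(X_G)+\beta\,d\sigma(X_G)+(t-\beta)\,d\tilde\sigma(X_G)\Bigr).
\]
The functions $\sigma$, $\tilde\sigma$ and $G$ are bounded and do not depend on $\kappa$. The forms $d\sigma$ and $d\tilde\sigma$ vanish on the discs $\{r\leq r_0\}$, and outside these discs $X_G$ does not depend on $\kappa$. The term $\lambda(X_G)$ is bounded by (a3). Therefore
\begin{equation}
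\label{positive}
|\alpha(W)-\kappa|\leq C',
\end{equation}
with $C'$ independent of $\kappa$. From now on, let $\kappa>2C'$. Then $\alpha$ is a positive contact form on $M'$. Its differential restricts to $\omega$ on each page, so $\alpha$ is adapted to the open book.

The Reeb vector field is $W/\alpha(W)$ away from the binding. Since $\beta'$ has integral 1, its first return map to the page $\{t=0\}$ is $F_0\circ\phi^1_{X_G}=f$. By (\ref{positive}), the first return time lies between $\kappa/2$ and $2\kappa$. On the complement of the binding, the Reeb flow with the measure $\alpha\wedge d\alpha$ is thus a suspension of $(f,\omega)$. It is ergodic by (a4).

Let $\vol$ be the total contact volume, and let $A:=\int_\Sigma\omega=\sum_jL_j$. By the ergodic theorem, for almost every point $z$ of the page the time $t_n$ of the $n$-th return satisfies $t_n/n\to\vol/A$. Let $U$ be as in the proof of Proposition \ref{prop2}. If $z$ and $f^n(z)$ are both in $U$, then $\|df^n(z)\|$ agrees, up to a bounded factor, with the norm of the linearized time-$t_n$ Reeb flow on $\ker\alpha$. Almost every $z\in U$ returns to $U$ infinitely often. Computing the top Lyapunov exponent $\chi_+$ of the flow along these returns, we deduce from (a5) and the ergodic theorem that
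\begin{equation}
\label{exponent}
0<\chi_+\leq\frac{1}{\vol}\int_X\log\|df\|\;\omega\leq\frac{C\log(2+\max_ja_j)}{\vol}.
\end{equation}
The other exponent along $\ker\alpha$ is $-\chi_+$, because the flow preserves $d\alpha$.

By Katok and Burns \cite[Theorem 3.6]{kb94}, a smooth Reeb flow on a closed manifold is Bernoulli on every ergodic component of positive volume on which all the Lyapunov exponents, except the one in the flow direction, are non-zero. Hence the Reeb flow of $\alpha$ is Bernoulli.

It remains to normalize the volume. The form $\alpha/\sqrt{\vol}$ has volume 1, and its Reeb flow is that of $\alpha$ sped up by the factor $\sqrt{\vol}$. By Ruelle's inequality, its metric entropy is at most $\chi_+\sqrt{\vol}$. By (\ref{choice}) and (\ref{positive}), the numbers $a_j$ grow linearly in $\kappa$, while $\vol\geq\kappa A/2$ grows at least quadratically. So (\ref{exponent}) gives
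\[
\chi_+\sqrt{\vol}=O\Bigl(\frac{\log\kappa}{\kappa}\Bigr) \qquad \mbox{for } \kappa\to+\infty.
\]
The entropy is therefore as small as we wish when $\kappa$ is large, and the theorem is proved. \qed

\end{document}
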